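\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\eps}{\epsilon}

\title{Superpolynomial Smoothed Complexity of Random-Facet\\ in Linear Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Random-Facet pivoting rule for the Simplex algorithm does not have polynomial smoothed complexity. We construct linear programs with $n$ constraints on which it performs $n^{\Omega(\sqrt{\log n/\log\log n})}$ pivots with high probability, after every coefficient, zero or not, has been perturbed by Gaussian noise of inverse polynomial magnitude. The starting vertex is fixed before the noise is drawn. The bound holds in fact for every nondegenerate perturbation within an inverse polynomial radius, and also for the one-permutation and dual versions of the rule. Our programs make the algorithm measure the noise and cancel it digit by digit, using the facets that it selects at random as memory.
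\end{abstract}

\section{Introduction}

A \emph{local search} algorithm repeatedly replaces its solution by a better neighbor, and its \emph{pivoting rule} decides which neighbor to take. Many such algorithms are fast in practice and exponential in the worst case. \emph{Smoothed analysis}, introduced by Spielman and Teng \cite{ST} for the Simplex algorithm, addresses this gap by measuring the running time after a small random perturbation of the input.

For local search on cuts, the resulting bounds do not depend on the pivoting rule. When all edge weights of a complete graph are perturbed, every implementation of FLIP for Max-Cut takes polynomial time \cite{ABPW}. Chen, Guo, Vlatakis-Gkaragkounis and Yannakakis \cite{CGVY} proved that every implementation of SWAP for Graph Partitioning takes quasipolynomial time. For the Simplex algorithm itself, the polynomial bound of \cite{ST} concerns one rule, the shadow vertex rule. Spielman and Teng asked about others, and named randomized pivoting rules among the good candidates for a smoothed analysis.

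In this paper we study \emph{Random-Facet}, the randomized rule of Kalai \cite{Kalai} and of Matou\v{s}ek, Sharir and Welzl \cite{MSW}. It picks a random facet containing the current vertex and optimizes over that facet recursively. If the result is not optimal, it pivots out of the facet and repeats. It was the first rule with a subexponential worst-case guarantee, namely $2^{O(\sqrt{d\log n})}$ expected pivots for $d$ variables and $n$ constraints. \emph{Does smoothing bring this bound down to a polynomial?}

We work in the model of Spielman and Teng. An adversary chooses a program $\max\{c\cdot\xi: M\xi\le h\}$ in which every row of $(M,h)$ has Euclidean norm at most $1$. An independent Gaussian with mean $0$ and standard deviation $\sigma$ is then added to every entry of $M$ and $h$. As in \cite{CGVY}, this is a \emph{full} perturbation: no zero pattern survives it. The smoothed complexity is polynomial if the expected number of pivots is bounded by a polynomial in $n$, $d$ and $1/\sigma$.

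\subsection{Related work: Smoothed analysis of the Simplex algorithm}

The shadow vertex analysis was improved in a long line of work, including \cite{Ver,DH,HLZ}. For small $\sigma$, Bach and Huiberts \cite{BH} obtain $O(\sigma^{-1/2}d^{11/4}\log^{7/4}n)$ pivots. The lower bounds in this model \cite{HLZ,BH} are polynomial in $d$ and $1/\sigma$.

Superpolynomial smoothed lower bounds are known under \emph{structured} perturbations, which leave zero entries alone. The Klee--Minty cube \cite{KM} tolerates such noise, as observed in \cite{BBHK}. Christ and Yannakakis \cite{CY} proved such bounds for policy iteration, for all perturbations within an inverse polynomial radius. Michel and Scott \cite{MS} did so for $3$-FLIP on suitable non-complete graphs. These constructions rely on the absence of unintended interactions, which a full perturbation creates everywhere.

In the worst case, Friedmann, Hansen and Zwick \cite{FHZ11,FHZ14} proved a lower bound of $2^{\widetilde\Omega(n^{1/3})}$ for Random-Facet. Their programs use exponentially separated scales, which the noise erases. We know of no earlier superpolynomial lower bound for a randomized rule in the model of Spielman and Teng.

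\subsection{Our Contributions}

Our main result answers the question above in the negative.

\begin{theorem}\label{thm:gauss}
For infinitely many $n$ there are a program with $n$ constraints and $d<n$ variables, normalized as above, and a set of $d$ of its constraints, such that the following holds for every $0<\sigma\le n^{-24}$. With probability $1-o_n(1)$ over the noise and the choices of the algorithm, these constraints define a vertex of the perturbed polytope, and Random-Facet started at this vertex performs
$$n^{\Omega(\sqrt{\log n/\log\log n})}$$
pivots.
\end{theorem}

Taking $\sigma=n^{-24}$ rules out every bound polynomial in $n$, $d$ and $1/\sigma$. We deduce Theorem \ref{thm:gauss} from a stronger statement, in which the noise is chosen by an opponent who wants the algorithm to be fast.

\begin{theorem}\label{thm:main}
For infinitely many $n$ there are a program $\max\{\bar c\cdot x:\bar Ax=\bar b,\ x\ge0\}$ with $n$ variables and entries in $[-1,1]$, and a basis $B_0$, with the following property. Let $(A,b,c)$ be any nondegenerate program obtained by changing each entry of $(\bar A,\bar b,\bar c)$ by at most $n^{-20}$. Then its feasible region is bounded, $B_0$ is feasible, and with probability $1-o_n(1)$ Random-Facet performs $n^{\Omega(\sqrt{\log n/\log\log n})}$ pivots from $B_0$.
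\end{theorem}

The same programs are hard for two standard variants, defined in Section \ref{sec:variants}.

\begin{theorem}\label{thm:variants}
Theorems \ref{thm:gauss} and \ref{thm:main} also hold for one-permutation Random-Facet. The same lower bound holds for the dual algorithm of \cite{MSW} on Gaussian perturbations of the dual program, for $0<\sigma\le n^{-24}$.
\end{theorem}

\subsection{Our Approach}

The obstacle to a lower bound is the principle behind the upper bounds of \cite{ABPW,CGVY}. In a long execution most steps must gain very little, and after a full perturbation no prescribed quantity is likely to be very small. So the small numbers cannot be written into the input. The algorithm has to produce them.

A recursive call of Random-Facet deletes random nonbasic variables and returns the optimum of what remains. We never follow the pivots inside such a call. We only compute the optima of a nested sequence of subprograms, one for each \emph{stage} $r=1,\ldots,R$. Stage $r$ works at scale $w_r=Z^{-2r}$, where $Z$ is a large parameter, and the last of these scales is far below the noise. As in \cite{FHZ11,FHZ14}, we duplicate variables to control when they are likely to be deleted.

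Consider a constraint that will be needed at a much later stage. We want to make its slack tiny, although the noise has changed it by an unknown amount. We attach to it a \emph{chain} of variables $t_1,t_2,\ldots$ with $t_j\le w_r+t_{j+1}$, and we let $t_1$ relax the constraint by $\alpha t_1$ for a small $\alpha$. Thus $t_1$ can reach $qw_r$ only if $t_1,\ldots,t_q$ are all available. At stage $r$ another variable takes away more slack than the constraint has, and the optimum uses the chain to buy back exactly what is missing. The position $q$ of the chain is a measurement of the noise. The variables beyond $t_q$ are nonbasic, so Random-Facet deletes most of them, which caps the chain within $Z$ steps of $q$. We then make the chain profitable, and it runs to its cap. The remaining slack is $O(\alpha Zw_r)$, whatever the noise was. The next stage repeats this at a finer scale.

The constraints of the chains need the same treatment, which threatens to multiply the size of the program at every stage. However, a movement at scale $w_r$ disturbs unrelated constraints only by $w_r$ times the noise. This is harmless for the next $u\approx\sqrt R$ stages, so the size is multiplied only once every $u$ stages. A similar exchange of size for precision underlies the differencing method of Karmarkar and Karp \cite{KK}.

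Finally, each stage has $Z$ \emph{switches}. Turning on any one of them makes the next stage profitable, through a price mechanism like that of deformed products \cite{KM,AZ}. This gives each stage at least $\sqrt Z$ recursive calls of the next stage. The program has size $Z^{O(\sqrt R)}$, and the recursion tree has size $Z^{\Omega(R)}$.

\subsection{Organization of the paper}
Section \ref{sec:prelim} defines the algorithm and the hard program. Section \ref{sec:main} states the main lemma and derives Theorems \ref{thm:main} and \ref{thm:gauss} from it. Sections \ref{sec:dual} and \ref{sec:primal} prove the main lemma, treating reduced costs and feasibility in turn. Section \ref{sec:variants} handles the variants.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\ldots,n\}$, and $a\pm b$ stands for a number in $[a-b,a+b]$.

\subsection{Linear Programs and Random-Facet}

Consider $\max\{c\cdot x:Ax=b,\ x\ge0\}$ with $m$ rows and $n$ variables. A basis $B$ has \emph{multipliers} $y^\top=c_B^\top A_B^{-1}$, and the \emph{reduced cost} of a variable $e$ is $c_e-y\cdot A_e$. The program is \emph{nondegenerate} if all basic variables are positive in every feasible basis. For a set $F$ of variables, $\LP(F)$ is the program with all other variables set to zero. In a nondegenerate program, a feasible basis $B\subseteq F$ whose reduced costs on $F\setminus B$ are negative is the only optimal basis of $\LP(F)$.

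Given $F$ and a feasible basis $B\subseteq F$, Random-Facet solves $\LP(F)$ as follows.
\begin{quote}
\emph{If $F=B$, return $B$. Otherwise pick $e\in F\setminus B$ uniformly at random and call the algorithm on $(F\setminus\{e\},B)$, obtaining $B^*$. If the reduced cost of $e$ at $B^*$ is not positive, return $B^*$. Otherwise pivot $e$ into $B^*$, obtaining $B'$, and return the result of a call on $(F,B')$.}
\end{quote}
Unrolling the first recursive call gives an equivalent description. A call $(F,B)$ gives the variables of $F\setminus B$ independent uniform \emph{labels} in $[0,1]$ and examines them in increasing order. When it examines $e$, it holds an optimal basis of $\LP(G_e)$, where
$$G_e=B\cup\{e'\in F\setminus B: e'\text{ has a smaller label than }e\}.$$
If $e$ has positive reduced cost there, the call pivots and \emph{spawns} the call $(G_e\cup\{e\},B')$, which draws fresh labels. Each spawned call accounts for one pivot.

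\subsection{The Hard Program}

Throughout, $k$ is a sufficiently large integer, and
\begin{gather*}
R=10k^2,\qquad u=10k,\qquad Q=k^8,\qquad Z=k^k,\qquad N=Z^4,\\
w_r=Z^{-2r},\qquad \alpha=w_u/Z^5,\qquad \delta=\alpha/N^4 .
\end{gather*}
We first define a \emph{type program}, whose variables we call \emph{types}. Its rows are divided into \emph{levels} $1,\ldots,R$. Each row has one \emph{main variable} and one \emph{rest variable}, and both have the level of the row. For $r=R,R-1,\ldots,1$, level $r$ has one row for each of the following main variables:
\begin{enumerate}
\item \emph{switches} $a_{r,j}$ and \emph{followers} $f_{r,j}$ for $j\in[Z]$, where $(a_{r,j},f_{r,j})$ is called a \emph{pair};
\item a \emph{shift} $v_r$;
\item for every row $i$ of level greater than $r+u$, a \emph{chain} of \emph{links} $t_{r,i,1},\ldots,t_{r,i,N}$.
\end{enumerate}
A variable with an index out of range stands for $0$. Let
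$$S_r=v_{r+1}+\sum_{j\in[Z]}a_{r+1,j}+\alpha\sum_i t_{r,i,1}.$$
The table assigns to each row a linear form $W$, called its \emph{width}, and a number $\rho$. Here $s$ is the rest variable of the row. The third column is the objective coefficient of the main variable; rest variables have coefficient $0$.
$$
\begin{array}{l|l|l|c}
\text{main variable}&\text{width }W&\text{objective coefficient}&\rho\\\hline
a_{r,j}&a_{r,j}+s-f_{r,j}-S_r&\gamma_r&1\\
f_{r,j}&f_{r,j}+s+S_r&-Z^{-3}&2\\
v_r&v_r+s&\gamma_r&1\\
t_{r,i,j}&t_{r,i,j}+s-t_{r,i,j+1}&-\alpha p_{r,i}\text{ if }j=1,\quad -\delta\text{ if }j>1&j
\end{array}
$$
Here $\gamma_1=1$, $\gamma_r=-1/Z$ for $r>1$, and $p_{r,i}=\frac14+(r+\rho_i)/N^2$. The constraint of a row $i$ of level $\ell$ is
\begin{equation}\label{eq:row}
W_i+\alpha\sum_{1\le r<\ell-u}\Big(\frac N2\,v_r-t_{r,i,1}\Big)-w_u\,v_{\ell-u}=\bar b_i,
\qquad
\bar b_i=\begin{cases}w_\ell&\text{if }\ell\le u,\\ \alpha&\text{if }\ell>u.\end{cases}
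\end{equation}
When a chain is understood, we write $t_j$, $s_j$, $W_j$ and $y_j$ for its $j$-th link and for the rest variable, width and multiplier of that link's row.

The program $(\bar A,\bar b,\bar c)$ is obtained by replacing each type with $Q^g$ \emph{copies} of its column. The \emph{exponent} $g$ is $2r$ for a switch of level $r$, is $2r+1$ for the other main variables of level $r$, and is $2R+1$ for rest variables. Copies are numbered $0,1,\ldots$, and copy $\nu$ has the objective coefficient of its type minus $\nu n^{-8}$, where $n$ is the total number of copies. The value of a type is the sum of the values of its copies. The basis $B_0$ consists of copy $0$ of every rest variable, so $\bar A_{B_0}=I$.

\begin{lemma}\label{lem:size}
The number of rows is $m\le Z^{5k}$, and $Z^{160k}\le n\le Z^{166k}$.
\end{lemma}
\begin{proof}
Let $m_r$ be the number of rows of level at least $r$. Then $m_r\le R(2Z+1+Nm_{r+u})$, so $m_r+1\le Z^5(m_{r+u}+1)$. Since $R/u=k$, we get $m\le Z^{5k}$. Also $Q^{2R+1}\le n\le 2mQ^{2R+1}$ and $Q^{2R}=Z^{160k}$.
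\end{proof}

Since $w_u=Z^{-20k}$, we have the following bounds, which we use freely:
$$mNw_u\le Z^{-k},\qquad \alpha N\le w_u,\qquad 1/\delta\le n,\qquad 2N/\alpha\le n.$$

\subsection{Perturbations}

From now on $(A,b,c)$ is a fixed nondegenerate program whose entries are within $n^{-20}$ of those of $(\bar A,\bar b,\bar c)$. Bases and reduced costs refer to it unless we say otherwise.

\begin{lemma}\label{lem:start}
The feasible region is bounded. The basis $B_0$ is feasible, and in its solution $x^0$ the rest variable of row $i$ equals $\bar b_i\pm n^{-18}$.
\end{lemma}
\begin{proof}
Multiply row $i$ by $\rho_i$ and add up the rows. In the type program, rest variables and switches get coefficient at least $1$. Followers and links $t_j$ with $j>1$ get coefficient $1$. Shifts get at least $1-mNw_u$, and first links get at least $1-\alpha N$. All coefficients remain positive after the perturbation, which proves boundedness. The second claim follows from $\bar A_{B_0}=I$ and $\bar b_i\ge1/n$.
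\end{proof}

\begin{lemma}\label{lem:perturb}
Let $B$ consist of one copy of each type in a basis of the type program whose inverse has entries of absolute value at most $n$. Then $B$ is a basis, and:
\begin{enumerate}
\item the entries of $A_B^{-1}A$ are within $n^{-14}$ of those of $\bar A_B^{-1}\bar A$;
\item the reduced cost of a variable is within $n^{-3}$ of that of its type in the type program;
\item a copy of a basic type that has a higher number than the basic copy has negative reduced cost.
\end{enumerate}
\end{lemma}
\begin{proof}
In the $\ell_\infty$ operator norm, $\|\bar A_B^{-1}\|\le n^2$ and $\|A_B-\bar A_B\|\le n^{-19}$. So $A_B$ is invertible and $\|A_B^{-1}-\bar A_B^{-1}\|\le2n^{-15}$, which gives the first claim. It follows that reduced costs are within $n^{-12}$ of those in $(\bar A,\bar b,\bar c)$. The terms $\nu n^{-8}\le n^{-7}$ change the reduced costs of the type program by at most $n^{-7}(1+n^3)$, which gives the second claim. In $(\bar A,\bar b,\bar c)$, a higher-numbered copy of a basic type has reduced cost at most $-n^{-8}$, which gives the third.
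\end{proof}

\section{Main Lemma and the Proof of Theorems \ref{thm:main} and \ref{thm:gauss}}\label{sec:main}

We single out certain calls as \emph{stage-$r$ calls}. The initial call $([n],B_0)$ is the only stage-$0$ call. The others are defined inductively by the next definition and lemma, and each of them has a distinguished variable, its \emph{trigger}.

\begin{definition}\label{def:cont}
Let $r\in[R]$ and let $(F,B)$ be a stage-$(r-1)$ call. A \emph{continuation} of it consists of a set $G$ with $B\subseteq G\subseteq F$ and a variable $e\in F\setminus G$ such that:
\begin{enumerate}
\item[(C1)] $e$ is a copy of a switch of level $r$, and this switch has no copy in $G$;
\item[(C2)] every rest variable, and every follower, shift and link of level $r$, has a copy in $G$;
\item[(C3)] if $r>1$, the follower paired with the trigger of $(F,B)$ has no copy in $G$;
\item[(C4)] if $r>1$, then whenever $Z$ consecutive links of a chain of level $r-1$ have no copy in $B$, at least one of them has no copy in $G$.
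\end{enumerate}
\end{definition}

\begin{lemma}[Main Lemma]\label{lem:main}
Let $(G,e)$ be a continuation of a stage-$(r-1)$ call. Then $\LP(G)$ has a unique optimal basis, and $e$ has positive reduced cost there. The basis $B'$ obtained by pivoting $e$ in has at most one copy of each type. It has no copy of the follower paired with $e$, and no copy of a main variable of level greater than $r$.
\end{lemma}

We declare $(G\cup\{e\},B')$ a stage-$r$ call with trigger $e$. Lemma \ref{lem:main} is deterministic, and its proof occupies Sections \ref{sec:dual} and \ref{sec:primal}. We first use it to prove the theorems.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\tau=Q^{-2}$, $\eps=1/(10R)$ and $\mu=\lceil\sqrt Z\rceil$. Call a stage-$r$ call $(F,B)$ \emph{balanced} if, for each type of exponent $g>2r$, the number of its copies in $F$ is within a factor $(1+\eps)^{2r}<2$ of $Q^{g-2r}$. The initial call is balanced.

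We claim that for $r\in[R]$, a balanced stage-$(r-1)$ call $(F,B)$ spawns at least $\mu$ balanced stage-$r$ calls with probability at least $1-5/Q$. Consider the following events for its labels.
\begin{enumerate}
\item Every type of exponent at least $2r+1$, with $\nu$ copies in $F$ say, has at least $\tau\nu/(1+\eps)$ copies with label below $\tau$. It has at most $(1+\eps)^2\tau\nu-1$ copies with label at most $(1+\eps)\tau$.

Here $\tau\nu\ge Q/2$, and at most one copy is in $B$. By the Chernoff bound, the event fails with probability at most $2m\exp(-\Omega(\eps^2Q))=\exp(-\Omega(k^4))$.

\item If $r>1$, no copy of the follower paired with the trigger has label at most $2\tau$.

This follower has at most $2Q$ copies in $F$, so the event fails with probability at most $4/Q$.

\item If $r>1$, every $Z$ consecutive links of level $r-1$ without copies in $B$ include one that has no copy with label at most $2\tau$.

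Each link has at most $2Q$ copies in $F$, and distinct links are independent. So the event fails with probability at most $m(4/Q)^Z$.

\item For at least $\mu$ switches of level $r$, the smallest label of a copy lies in $[\tau,(1+\eps)\tau]$.

Each of these $Z$ switches has between $Q^2/2$ and $2Q^2$ copies in $F$, and none in $B$. So each qualifies independently, with probability at least
$$(1-\tau)^{2Q^2}\big(1-(1-\eps\tau)^{Q^2/2}\big)\ge\eps/30.$$
The event fails with probability $\exp(-\Omega(\eps Z))$.
\end{enumerate}
All four events hold with probability at least $1-5/Q$. In that case take a switch from the fourth event, and let $e$ be its copy of smallest label. Then $(G_e,e)$ satisfies (C1), and the first three events give (C2), (C3) and (C4). By Lemma \ref{lem:main}, the algorithm spawns a stage-$r$ call when it examines $e$. This call is balanced by the first event, which proves the claim.

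Whenever the four events hold, select $\mu$ of these calls by a fixed rule. The selected calls form a subtree of the complete $\mu$-ary tree of depth $R$. Each of the $\mu^R$ leaves is present with probability at least $1-5R/Q$. By Markov's inequality, at least half of the leaves are present with probability at least $1-10R/Q=1-o_n(1)$. The number of pivots is then at least
$$\mu^R/2\ \ge\ Z^{5k^2}/2\ \ge\ n^{k/34},$$
by Lemma \ref{lem:size}. The same lemma gives $\log n=\Theta(k^2\log k)$, so $k=\Theta(\sqrt{\log n/\log\log n})$. Boundedness and the feasibility of $B_0$ are Lemma \ref{lem:start}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
Write $\bar A=(I,\bar A')$ and $\bar c=(0,\bar c')$, with the columns of $B_0$ first, and let $d=n-m$. Take the program
$$\max\{\bar c'\cdot\xi:\ \bar A'\xi\le\bar b,\ -\xi\le0\},\qquad \xi\in\mathbb R^d,$$
and divide each of its $n$ constraints by $n$, so that all rows have norm at most $1$. The starting constraints are $-\xi\le0$.

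Almost surely no point lies on more than $d$ of the perturbed hyperplanes. With probability $1-o_n(1)$, every noise entry has absolute value at most $n\sigma$. After multiplying by $n$ again, the constraints read $A'\xi\le b'$ and $-(I+E)\xi\le z$, where the entries of $A'-\bar A'$, $b'-\bar b$, $E$ and $z$ are at most $n^{-22}$ in absolute value. Let $x'$ and $x''$ be the slacks of the two groups of constraints. Eliminating $\xi=(I+E)^{-1}(x''-z)$ gives
$$x'+A'(I+E)^{-1}x''=b'+A'(I+E)^{-1}z,\qquad x',x''\ge0,$$
with objective $\bar c'^{\top}(I+E)^{-1}x''$ up to a constant. The entries of $(I+E)^{-1}-I$ are at most $2n^{-22}$ in absolute value. So this is a nondegenerate program within $n^{-20}$ of $(\bar A,\bar b,\bar c)$. Restricting to a facet is the same as deleting its slack variable, so Theorem \ref{thm:main} applies.
\end{proof}

\section{Patterns and Their Reduced Costs}\label{sec:dual}

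This section concerns only the type program. We describe the bases that will turn out to be optimal.

\begin{definition}\label{def:pattern}
For $r\in[R]$, an \emph{$r$-pattern} is a set of types composed as follows.
\begin{enumerate}
\item Each pair of level at most $r$ has one of three statuses. An \emph{idle} pair contributes the rest variables of its two rows. A \emph{spent} pair contributes its switch and its follower. An \emph{active} pair contributes its switch and the rest variable of the follower's row. Each level below $r$ has exactly one active pair, and level $r$ has none.
\item The shifts $v_1,\ldots,v_r$ belong to the pattern.
\item Each chain of level below $r$ has a \emph{cap} $\kappa$ with $1\le\kappa<N$. It contributes $t_1,\ldots,t_\kappa$ and $s_{\kappa+1},\ldots,s_N$.
\item Each chain of level $r$ has a \emph{position} $q$ with $1<q<N$. It contributes $t_1,\ldots,t_q$ and $s_q,\ldots,s_N$.
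\item The rows of levels $r+1,\ldots,r+u$ contribute their rest variables. Rows of greater level contribute nothing.
\end{enumerate}
The \emph{excluded} types of the pattern are the switches of idle pairs, the followers of active pairs, and the link $t_{\kappa+1}$ of each capped chain.
\end{definition}

A chain of level $r$ contributes $N+1$ types, which makes up for the row it is attached to. So a pattern has $m$ types.

\begin{lemma}\label{lem:dual}
An $r$-pattern is a basis of the type program, and the entries of its inverse have absolute value at most $n$. Every nonbasic type that is not excluded has reduced cost at most $-\delta$. The switch of an idle pair of level $r$ has reduced cost at least $1/2$.
\end{lemma}
\begin{proof}
For a vector $y$ indexed by the rows, let $y[z]$ be the entry for the row of the main variable $z$. Put $\pi_0=0$ and $\pi_\ell=\sum_j\big(y[a_{\ell,j}]-y[f_{\ell,j}]\big)$. The rest variable of row $i$ has reduced cost $-y_i$. For the main variables, the reduced costs are:
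\begin{align*}
a_{\ell,j}:&\quad \gamma_\ell+\pi_{\ell-1}-y[a_{\ell,j}],\\
f_{\ell,j}:&\quad -Z^{-3}+y[a_{\ell,j}]-y[f_{\ell,j}],\\
v_\ell:&\quad \gamma_\ell+\pi_{\ell-1}-y[v_\ell]+w_u\sum_{i\text{ of level }\ell+u}y_i-\frac{\alpha N}2\sum_{i\text{ of level}>\ell+u}y_i,\\
t_{\ell,i,1}:&\quad \alpha(\pi_\ell+y_i-p_{\ell,i})-y[t_{\ell,i,1}],\\
t_{\ell,i,j}\ (j>1):&\quad -\delta+y[t_{\ell,i,j-1}]-y[t_{\ell,i,j}].
\end{align*}

\emph{The inverse.} Set the reduced costs of the types in the pattern to zero, and read the equations in this order:
\begin{enumerate}
\item rest variables;
\item switches and followers, by increasing level;
\item each chain of level $r$, from $t_q$ down to $t_1$, where the equation of $t_{r,i,1}$ determines $y_i$;
\item shifts and capped chains, by decreasing level, each chain from $t_1$ up.
\end{enumerate}
Each equation contains exactly one new unknown, so the pattern is a basis.

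Now replace the objective coefficients by arbitrary numbers in $[-1,1]$ and solve in the same order. A spent pair adds at most $1$ to $|\pi_\ell|$, an idle pair at most $2$, and the active pair at most $2+|\pi_{\ell-1}|$. So $|\pi_\ell|\le2RZ\le Z^2$ for $\ell\le r$, and the multipliers found in the second step are at most $Z^2+2$ in absolute value. In the third step the link rows get at most $N$, and row $i$ gets at most $(N+1)/\alpha+Z^2\le2N/\alpha$. In the fourth step the bound $2N/\alpha$ persists by induction, because multipliers of greater levels enter with total weight at most $mw_u$. Hence every entry of the inverse is at most $2N/\alpha\le n$ in absolute value.

\emph{The multipliers.} We return to the true objective and put $h_\ell=\gamma_\ell+\pi_{\ell-1}$. The multipliers of the two rows of a pair of level $\ell\le r$ are $(0,0)$ if it is idle, $(h_\ell,h_\ell-Z^{-3})$ if it is spent, and $(h_\ell,0)$ if it is active. Therefore
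$$h_\ell\le\pi_\ell\le h_\ell+Z^{-2}\quad(\ell<r),\qquad 0\le\pi_r\le Z^{-2}.$$
Since $h_1=1$ and $h_{\ell+1}=\pi_\ell-1/Z$, we get $0.9\le h_\ell\le1$ for all $\ell\le r$.

Rows of levels $r+1,\ldots,r+u$ have multiplier $0$. In a chain of level $r$ we have $y_j=\max(q-j,0)\,\delta$. So the row $i$ to which it is attached has
\begin{equation}\label{eq:price}
y_i=p_{r,i}-\pi_r+(q-1)N^{-4}\in[1/5,1/2].
\end{equation}
The term $(q-1)N^{-4}$ is below $N^{-3}$. Hence, among rows of level greater than $r+u$, a larger value of $\rho$ gives a larger multiplier. Consequently, at every level $\ell>r$,
\begin{equation}\label{eq:mono}
y[a_{\ell,j}]\le y[f_{\ell,j}],\qquad \pi_\ell\le0,\qquad y[t_{\ell,i,j-1}]\le y[t_{\ell,i,j}].
\end{equation}

Finally we go through the levels $\ell=r,\ldots,1$, maintaining that all multipliers of greater levels lie in $[0,2]$. The shift has $y[v_\ell]=h_\ell\pm2mw_u\in[1/2,2]$. In a capped chain attached to row $i$ we have $y_j=0$ for $j>\kappa$, and for $j\le\kappa$,
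$$y_j=\alpha(\pi_\ell+y_i-p_{\ell,i})-(j-1)\delta\in[\alpha/2,3\alpha].$$

\emph{The reduced costs.} By the values above, every row whose rest variable is nonbasic has multiplier at least $\delta$. At levels up to $r$, the remaining nonbasic types that are not excluded are of two kinds. Followers of idle pairs have reduced cost $-Z^{-3}$. Links $t_j$ with $j>q$ or $j>\kappa+1$ have reduced cost $-\delta$.

At a level $\ell>r$ we use (\ref{eq:mono}). Switches and shifts have reduced cost at most $-1/Z+Z^{-2}+2mw_u$. Followers have at most $-Z^{-3}$, and links $t_j$ with $j>1$ have at most $-\delta$. For a first link $t_{\ell,i,1}$, row $i$ satisfies (\ref{eq:price}), so the reduced cost is at most
$$\alpha(p_{r,i}+N^{-3}-p_{\ell,i})\le\alpha(N^{-3}-N^{-2})\le-\delta.$$
Lastly, the switch of an idle pair of level $r$ has reduced cost $h_r\ge0.9$.
\end{proof}

\section{Finding the Optimal Basis}\label{sec:primal}

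We prove the following statement by induction on $r$. Lemma \ref{lem:main} follows from its parts (a) and (d), since the pair of $e$ is idle by (C1).

\begin{lemma}\label{lem:primal}
Let $(G,e)$ be a continuation of a stage-$(r-1)$ call $(F,B)$. Then $\LP(G)$ has a unique optimal basis $B^*$. This basis and its solution $x^*$ have the following properties.
\begin{enumerate}
\item[(a)] $B^*$ consists of the lowest-numbered copies in $G$ of the types of an $r$-pattern with all positions in $[N/4,3N/4]$. No excluded type has a copy in $G$.
\item[(b)] $W_i(x^*)=\big(1\pm\frac{r+1}Z\big)w_\ell$ for every row $i$ of level $\ell\le r+u$.
\item[(c)] A variable of level $\ell$ has value at most $2Nw_\ell$, and at most $3w_\ell$ unless it belongs to the row of a link. If it is basic, its value is at least $w_\ell/3$, except possibly for $t_q$ and $s_q$ in the chains of level $r$.
\item[(d)] The variable $e$ has positive reduced cost. When it enters, the leaving variable is the rest variable of its row, or $t_q$ or $s_q$ in a chain of level $r$.
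\end{enumerate}
\end{lemma}

If $r>1$, let $(G^-,e^-)$ be the continuation that produced $(F,B)$. Thus $F=G^-\cup\{e^-\}$. Let $x$ be the optimal solution of $\LP(G^-)$, for which the lemma holds by induction. If $r=1$, let $x=x^0$; by Lemma \ref{lem:start} it satisfies (b) with $0$ in place of $r$. Put $w=w_{r-1}$. In both cases the main variables of level at least $r$ vanish in $x$, and
\begin{equation}\label{eq:deep}
0\le W_i(x)\le2\alpha w\qquad\text{for every row $i$ of level at least }r+u.
\end{equation}
Indeed, these widths are $0$ when $r>1$, and $\alpha\pm n^{-18}$ when $r=1$.

\subsection{Choosing the Pattern}

The levels below $r-1$ keep their statuses and caps from the pattern of $G^-$. At level $r-1$, the pair of $e^-$ becomes active and the other pairs keep their statuses.

Consider a chain of level $r-1$ with position $q$. By (d) for $G^-$, its first $q-1$ links have copies in $B\subseteq G$. By (C4), one of $t_{q+1},\ldots,t_{q+Z}$ has no copy in $G$. We choose the cap $\kappa$ so that $t_{\kappa+1}$ is the first link without a copy in $G$. Then
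\begin{equation}\label{eq:cap}
q-1\le\kappa<q+Z.
\end{equation}
A pair of level $r$ is spent if its switch has a copy in $G$, and idle otherwise. The positions of the chains of level $r$ will be determined below.

Whatever these positions are, every type of the pattern has a copy in $G$. This follows from (C2), the choices just made, and the fact that $B\subseteq G$ retains the basic switches, followers, shifts and capped links of $G^-$ together with $e^-$. No excluded type has a copy in $G$, by (C3), the same choices, and $G\subseteq G^-\cup\{e^-\}$.

We turn an assignment to these types into an assignment to variables by using the lowest-numbered copy in $G$. At levels up to $r-2$ these are the same copies as in $x$, because those copies lie in $B$ and $G\subseteq G^-\cup\{e^-\}$.

\subsection{Solving the Unperturbed Equations}

We center the unperturbed system at $x$, so that all the noise accumulated so far goes into the right-hand side. Let
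$$\hat b=\bar Ax,\qquad \mathcal K=\{b':\|b'-\hat b\|_\infty\le\alpha w\}.$$

\begin{lemma}\label{lem:solve}
There is a continuous map $X$ on $\mathcal K$ such that, for every $b'\in\mathcal K$, the vector $X=X(b')$ is nonnegative and solves $\bar AX=b'$. It is supported on the chosen pattern for some positions in $[N/4,3N/4]$, it satisfies (b) and (c), and $\|X-x\|_\infty\le2Nw$.
\end{lemma}
\begin{proof}
We set the main variables of levels above $r$ to zero, and also the rest variables of levels above $r+u$. The other variables are determined in three steps, each of which is continuous in $b'$.

\emph{Step 1: Widths up to level $r+u-1$.} Go through these levels in increasing order. Equation (\ref{eq:row}), with right-hand side $b'_i$, determines $W_i$ from shifts of level at most $r-1$ and links of level at most $r-2$. The widths in turn determine the shifts and the capped chains. For $\ell\le r$, the shift $v_\ell$ equals the width of its row. A capped chain has
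$$t_j=W_j+\cdots+W_\kappa\quad(j\le\kappa),\qquad s_j=W_j\quad(j>\kappa).$$
Let $\Delta$ be the largest difference between one of these widths and its value at $x$. The same formulas hold at $x$ for shifts of level at most $r-1$ and for chains of level at most $r-2$. So these shifts change by at most $\Delta$ and these links by at most $N\Delta$. Hence $\Delta\le\alpha w+(2R\alpha N+w_u)\Delta$, which gives
\begin{equation}\label{eq:Delta}
\Delta\le2\alpha w=2w_{r+u-1}/Z^5.
\end{equation}
Thus each of these widths is $\big(1\pm\frac{r+1/2}Z\big)w_\ell$, where $\ell$ is its level.

\emph{Step 2: The remaining rows.} For a row $i$ of level at least $r+u$, let
$$L_i=b'_i-\alpha\sum_{1\le r'<r}\Big(\frac N2\,v_{r'}-t_{r',i,1}\Big).$$
Evaluated at $\hat b$ and $x$, this expression equals $W_i(x)$, which is bounded by (\ref{eq:deep}). Replacing $\hat b$ by $b'$ changes it by at most $\alpha w$. By (\ref{eq:Delta}), the shifts and the chains of level at most $r-2$ change it by at most $\alpha w$ in total.

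If $r>1$, there is also the chain of level $r-1$. At $x$, its first link equals $W_1+\cdots+W_{q-1}+t_q$ with $0\le t_q\le W_q$. Now it equals $W_1+\cdots+W_\kappa$. By (\ref{eq:cap}) and (\ref{eq:Delta}), the difference is at most $2Zw$. Altogether,
\begin{equation}\label{eq:L}
|L_i|\le3\alpha Zw=3\alpha Z^3w_r .
\end{equation}
If $i$ has level exactly $r+u$, then (\ref{eq:row}) says $W_i=L_i+w_uv_r$. By (\ref{eq:L}) we have $|L_i|\le3Z^{-2}w_{r+u}$, so $W_i=\big(1\pm\frac{r+1}Z\big)w_{r+u}$. This completes (b).

If $i$ has greater level, then $W_i=0$, and (\ref{eq:row}) says
$$t_{r,i,1}=\frac N2\,v_r-\frac{L_i}\alpha=\Big(\frac12\pm\frac1{100}\Big)Nw_r .$$
Complete this chain by setting
$$t_j=\max(0,\ t_1-W_1-\cdots-W_{j-1}),\qquad s_j=W_j-t_j+t_{j+1}.$$
Let $q$ be the last index with $t_q>0$. Since the widths are $(1\pm0.01)w_r$, we have $q\in[N/4,3N/4]$. For $j<q$ we have $s_j=0$ and $t_j\ge W_j$. Also $s_q\ge0$, and $s_j=W_j$ for $j>q$. So the chain has position $q$.

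At levels $r+1,\ldots,r+u$, each rest variable is set to the width of its row.

\emph{Step 3: The pairs.} Go through the levels $\ell=r,\ldots,1$, so that $S_\ell$ is already known. For a pair whose switch row and follower row have widths $W$ and $W'$, its two types in the pattern receive the values
\begin{equation}\label{eq:pairs}
\begin{array}{ll}
(W+S_\ell,\ W'-S_\ell)&\text{if the pair is idle or active},\\
(W+W',\ W'-S_\ell)&\text{if the pair is spent}.
\end{array}
\end{equation}
By induction the switches and the shift of level $\ell+1$ lie in $[0,3w_{\ell+1}]$, so
$$0\le S_\ell\le(3Z+3)w_{\ell+1}+2\alpha mNw_\ell\le5w_\ell/Z.$$
The values in (\ref{eq:pairs}) therefore lie in $[w_\ell/2,3w_\ell]$. Now all equations hold, $X\ge0$, and (c) holds.

\emph{The distance from $x$.} Variables of level at least $r-1$ lie in $[0,2Nw]$ in both $x$ and $X$. At lower levels the two vectors use the same variables. There the variables of shift rows and link rows change by at most $2\alpha Nw$, by (\ref{eq:Delta}). The quantity $S_{r-2}$ changes by at most $4Zw$, since the switches and the shift of level $r-1$ lie in $[0,3w]$ in both vectors.

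For $\ell<r-2$, the formulas (\ref{eq:pairs}) show that $S_\ell$ depends on $S_{\ell+1}$ only through the one active switch of level $\ell+1$, with coefficient $1$. By (\ref{eq:Delta}), its other terms change by at most $w$ in total. So every $S_\ell$ with $\ell\le r-2$ changes by at most $4Zw+Rw\le5Zw$. Hence the variables in (\ref{eq:pairs}) change by less than $2Nw$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:primal}}

Let $E=A-\bar A$, and define
$$\Phi(b')=\hat b-E\big(X(b')-x\big).$$
By Lemma \ref{lem:solve}, this map is continuous on $\mathcal K$, and
$$\|\Phi(b')-\hat b\|_\infty\le n\cdot n^{-20}\cdot2Nw\le\alpha w.$$
So $\Phi$ maps the box $\mathcal K$ into itself, and it has a fixed point $b'$ by Brouwer's theorem. For $x^*=X(b')$ we get
$$Ax^*=b'+Ex^*=\hat b+Ex=Ax=b.$$
Thus $x^*$ is feasible for the perturbed program. It is supported on a set $B^*$ as described in (a), and it satisfies (b) and (c).

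By Lemmas \ref{lem:dual} and \ref{lem:perturb}, $B^*$ is a basis, so $x^*$ is its basic solution. Every variable of $G\setminus B^*$ is either a higher-numbered copy of a basic type or a copy of a nonbasic type that is not excluded. In the first case its reduced cost is negative by Lemma \ref{lem:perturb}. In the second case it is at most $-\delta+n^{-3}<0$. Hence $B^*$ is the unique optimal basis of $\LP(G)$.

It remains to prove (d). The pair of $e$ is idle, so the reduced cost of $e$ is at least $1/2-n^{-3}$. In the unperturbed program, raising $e$ at rate $1$ lowers the rest variable of its row at rate $1$, and raises each of $S_{r-1},\ldots,S_1$ at rate $1$. By (\ref{eq:pairs}), the basic variables of pairs below level $r$ change at rates in $\{0,1,-1\}$. No other basic variable changes.

By Lemma \ref{lem:perturb}, the true rates are within $n^{-14}$ of these. The rest variable of the row of $e$ is at most $3w_r$, so the step has length at most $4w_r$. A basic variable of level below $r$ loses at most $8w_r<w_{r-1}/3$, and stays positive by (c). Any other basic variable not listed in (d) has value at least $w_{r+u}/3$ and loses at most $4n^{-14}w_r$, so it stays positive as well. This proves (d), and with it Lemma \ref{lem:primal} and the Main Lemma.\qed

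\section{The One-Permutation and Dual Algorithms}\label{sec:variants}

\emph{One-permutation Random-Facet} \cite{FHZ14} draws a single random order of the variables, and always deletes the variable of $F\setminus B$ that comes last in it. In our description, the labels are drawn once and shared by all calls.

The \emph{dual algorithm} of \cite{MSW} solves $\min\{b\cdot y:A^\top y\ge c\}$. It removes a random constraint outside the current basis and solves the rest recursively. If the solution violates the removed constraint, it recomputes the basis with that constraint added, and recurses on all the constraints.

\begin{proof}[Proof of Theorem \ref{thm:variants}]
We start with the one-permutation rule. Let $\tau=Q^{-2}$. With probability $1-o_n(1)$ the labels have the following properties for every $r\in[R]$.
\begin{enumerate}
\item Every type of exponent at least $2r+1$ has a copy with label below $\tau^r$. This fails for a given type with probability at most $e^{-Q}$.
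\item Every $Z$ consecutive links of level $r$ include one that has no copy with label at most $2\tau^{r+1}$. This fails for given links with probability at most $(2/Q)^Z$.
\item At least $\sqrt Z$ pairs of level $r$ are \emph{good}, meaning that the smallest label of a copy of the switch lies in $[\tau^r,2\tau^r]$ and no copy of the follower has label at most $2\tau^{r+1}$. Each pair is good independently with probability $e^{-1}-e^{-2}-o(1)$.
\end{enumerate}
Choose any good pair at each level $r$, and let $e_r$ be the copy of its switch with the smallest label. We claim that the algorithm makes nested calls of stages $1,\ldots,R$ with triggers $e_1,\ldots,e_R$, and that the stage-$r$ call contains all variables with label at most that of $e_r$.

Suppose that the stage-$(r-1)$ call $(F,B)$ has been made. Since $2\tau^r<\tau^{r-1}$, the set $G_{e_r}$ consists of $B$ and all variables with a smaller label than $e_r$. The basis $B$ has no copy of a switch of level $r$, and no copy of the follower paired with its trigger. So the three properties give (C1)--(C4), and Lemma \ref{lem:main} proves the claim. Different choices of pairs give different stage-$R$ calls, so there are at least $Z^{R/2}$ pivots. The reduction in the proof of Theorem \ref{thm:gauss} applies without change.

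For the dual algorithm, constraints correspond to the variables of the primal program, and violated constraints to positive reduced costs. Recomputing the basis is one primal pivot. So, started from $B_0$, it runs through the same bases as Random-Facet. Take the program $\min\{\bar b\cdot y:\bar A^\top y\ge\bar c\}$ and divide its constraints by $n$. With probability $1-o_n(1)$, Gaussian noise with $\sigma\le n^{-24}$ changes the entries of $\bar A$ and $\bar c$ by at most $n^{-22}$. Almost surely $\bar b\ne0$ lies in the span of no $m-1$ perturbed columns, so the primal program is nondegenerate. Theorem \ref{thm:main} now applies.
\end{proof}

\section{Conclusions}

We showed that Random-Facet needs a superpolynomial number of pivots on all nondegenerate programs in a ball of inverse polynomial radius. So the polynomial smoothed bound for the shadow vertex rule does not extend to this rule. Neither does a full perturbation give the Simplex algorithm the rule-independent polynomial bound that it gives FLIP. Several questions remain.

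1. What is the smoothed complexity of Random-Facet? Our lower bound is only quasipolynomial, and we prove no matching upper bound. The construction cannot give much more, because every additional block of digits multiplies its size.

2. Is the smoothed complexity of Random-Edge polynomial? Our memory consists of improving variables that the algorithm has deleted, and Random-Edge never sets an improving variable aside. The same question can be asked about the maximum-increase rule.

3. Our instances are far from random. Is Random-Facet polynomial when the entire constraint matrix is Gaussian?

\end{document}
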